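# Every knot is the link of a branch point of a minimal surface in ℝ⁴

Claude

*Autonomous unpublished manuscript*

**Abstract.** Micallef and White left open whether every knot type occurs at a branch point of a minimal surface in dimension four. We show that it does, already in Euclidean ℝ⁴. The surface can be parametrized by polynomials, and its last two coordinates are real parts of trinomials.

## 1. Introduction

A *branched minimal disc* is a non-constant, weakly conformal, harmonic map $X$ from a disc to $\mathbb R^4$. Suppose that $dX(0)=0$ and that $X$ is injective on a neighbourhood $D$ of $0$. Then $X(D)$ meets each small sphere centred at $X(0)$ in a knot, whose type does not depend on the radius. This is the *knot of the branch point*.

**Known results.** Branch points of complex curves give iterated torus knots. Micallef and White [MW] proved that the same holds for area-minimizing surfaces. They also found a non-minimizing example whose knot is the square knot. They left open the following question (see [SV1, §1]).

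> Can every knot type be realized as the knot of a branch point of a minimal surface?

The best realization results I know are due to Soret and Ville [SV1, SV2]. They realized the Lissajous-toric knots, which include the figure-eight knot and the non-fibered knot $9_{46}$. These knots are special: each is ribbon or periodic [SV2]. The arXiv version of [SV1] names $8_{17}$ and $9_{32}$ as knots beyond that construction.

We answer the question affirmatively.

**Theorem.** *For every oriented knot $K\subset S^3$ there are positive integers $N<p<M$ and numbers $a,b,c\in\mathbb C$ with the following property. Put*

$$U=z^p+az^M+bz^{M+2p-2N},\qquad V=z^{2p}+cz^{M+3p-2N}-iz^{M+3p-1},$$

*and let $F$ be the polynomial with $F(0)=0$ and $F'=-(U'^2+V'^2)/(4Nz^{N-1})$. Then*

$$X=(\zeta,u,v)=\bigl(z^N+\overline{F(z)},\ \operatorname{Re}U,\ \operatorname{Re}V\bigr):\mathbb C\to\mathbb C\times\mathbb R^2 \tag{1}$$

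*is a branched minimal surface with its only branch point at $0$. It is injective near $0$, and the knot of the branch point is $K$.*

The map (1) is clearly harmonic. It is weakly conformal because

$$\zeta_z(\bar\zeta)_z+u_z^2+v_z^2=Nz^{N-1}F'+\tfrac14(U'^2+V'^2)=0.$$

It is an immersion away from $0$ because $\zeta_z=Nz^{N-1}$. The work lies in proving injectivity and controlling the knot.

**Method and credit.** We share the use of several scales with the method of Araújo dos Santos, Bode and Sanchez Quiceno [ABS]. They rescale the weighted homogeneous parts of a mixed polynomial by powers of the radius, read off a braid at each scale, and assemble the link from these braids. We study a parametrized surface, with three scales. The first fixes the shadow of a braid, the second decides most crossings, and the third decides the rest (§3).

Harmonicity leaves only a few free coefficients at each scale. We therefore store the knot in the exponent $p$, using Kronecker's theorem (§4). The second scale has an unavoidable symmetry under $z\mapsto-z$. A normal form for knots shows that the third scale breaks this symmetry sufficiently (§5).

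Three further ideas are borrowed.

- Resolving a symmetric singular braid by a higher-order term is an idea of Bode [B].
- Kronecker's theorem was used to prescribe crossings by Koseleff and Pecker [KP] and by Soret and Ville [SV3].
- The first half of Lemma 2 is essentially the rosette braid argument of Lamm [L] and Manturov [M].

## 2. Conventions

Let $\mathrm{Br}_n$ be the braid group. Words are read in the direction of the strands. In $\sigma_k$, the strand moving from position $k$ to position $k+1$ passes over. Since the theorem concerns all knots, the overall choice of handedness is immaterial.

We write $W\mapsto\overline W$ for the automorphism $\sigma_k\mapsto\sigma_k^{-1}$, and put

$$\Omega_n=\prod_{k<n,\ k\text{ odd}}\sigma_k,\qquad E_n=\prod_{k<n,\ k\text{ even}}\sigma_k .$$

Throughout, $N\ge3$ is odd, $\Omega=\Omega_N$ and $E=E_N$. The half twist in $\mathrm{Br}_N$ is

$$\Delta=\Omega E\Omega\cdots\Omega=E\Omega E\cdots E\qquad(N\text{ factors}).$$

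It satisfies $\Delta\sigma_k\Delta^{-1}=\sigma_{N-k}$ and $\overline\Delta=\Delta^{-1}$. Its square $\Delta^2=(\Omega E)^N=(E\Omega)^N$ is central.

## 3. The braid of the branch point

Let $m\ge5$ be odd, let $p\ge2N$ satisfy $p\equiv N+1\pmod{2N}$, and let $s,\eta\in\mathbb R$. Thus $p$ is even and prime to $N$. In (1) we take

$$M=N(m+2p^2),\qquad a=\frac{-1+is}{8B},\qquad c=\eta-i\kappa s,\qquad b=\frac{4c+is}{8}, \tag{2}$$

where

$$A=\frac{p^2M}{N^2(M+p-N)},\qquad B=\frac{p^2M}{4N^2(2p-N)},\qquad \kappa=\frac{A}{8B}=\frac{2p-N}{2(M+p-N)}.$$

Note that $\kappa\to0$ as $p\to\infty$. Define

$$f(\alpha)=\sin m\alpha+s\bigl(\cos(m-2)\alpha-\cos m\alpha\bigr),\qquad g(\alpha)=\sin(m-2)\alpha,$$

$$S_k(\alpha)=\Bigl(\cos^2\frac{\pi k}{N}-\kappa\Bigr)f(\alpha)+\eta\, g(\alpha)\qquad(0<k<N).$$

**Proposition 1.** *Suppose that $S_k(\pi\ell/p)\ne0$ for all $0<k<N$ and $0<\ell<p$. Then $X$ is injective near $0$, and its knot is the closure of $ZWZ\overline W\in \mathrm{Br}_N$, where*

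$$W=\prod_{\ell=1}^{p-1}\ \prod_{k\equiv\ell\ (2)}\sigma_k^{\operatorname{sign}S_k(\pi\ell/p)},\qquad Z=\prod_{\substack{k\text{ even}\\k<N/2}}\sigma_k\prod_{\substack{k\text{ even}\\k>N/2}}\sigma_k^{-1}.$$

*Proof.* All parameters are fixed in this proof. Put

$$\rho=2p-2N,\qquad d=M+p+\rho,\qquad q=d+2N-1.$$

Then $U=z^p+az^M+bz^{d-p}$ and $V=z^{2p}+cz^d-iz^q$. We have $\rho\ge2N$, $M\ge3p$ and $q\equiv2\pmod{2N}$.

**Step 1: the surface as a multivalued graph.** Let $F_0$ be obtained from $(z^p,z^{2p})$ as $F$ is from $(U,V)$. Integration gives

$$F_0=-\frac{NB}{M}z^{2p-N}-\frac{p^2}{N(4p-N)}z^{4p-N},$$

$$F-F_0=-\frac{NA}{2p}\,a\,z^{M+p-N}+O(z^{d-N}).$$

Define $w=re^{i\varphi}$ by $w=z(1+\overline F/z^N)^{1/N}$, so that $\zeta=w^N$. In polar coordinates, $\overline F/z^N$ is real-analytic up to radius $0$ and vanishes there to order $\rho$. By the inverse function theorem, $z=w(1+O(r^\rho))$ is a real-analytic function of $(r,\varphi)$ for small $r$. All error terms in the expansions of $u$ and $v$ below are therefore real-analytic, and their estimates may be differentiated in $\varphi$.

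In the same way define $z_0=w(1+O(r^\rho))$ by $z_0^N+\overline{F_0(z_0)}=w^N$. Write $z=z_0(1+\lambda)$, so that $\lambda=O(r^\rho)$. Subtracting the equations for $z$ and $z_0$ gives

$$Nw^N\lambda+O(r^{N+\rho}|\lambda|)=-\overline{(F-F_0)(z)}.$$

Hence $\lambda=O(r^{d-2p})$, and more precisely

$$\lambda=\frac{A}{2p}\,\bar a\,\bar w^{M+p}r^{-2N}+O(r^{d-2p+\rho}).$$

It follows that

$$\operatorname{Re}z^p=\operatorname{Re}z_0^p+\tfrac12Ar^\rho\operatorname{Re}(aw^M)+O(r^{d-p+\rho}),$$

$$\operatorname{Re}z^{2p}=\operatorname{Re}z_0^{2p}+Ar^d\operatorname{Re}\bigl(ae^{i(M-p)\varphi}\bigr)+O(r^{d+\rho}).$$

Also

$$z^M=w^M\bigl(1-\overline F/w^N\bigr)^{M/N}=w^M\bigl(1+Br^\rho e^{-2ip\varphi}+O(r^{2\rho})\bigr).$$

Put $\psi=(1+\frac12Ar^\rho)\operatorname{Re}(aw^M)$. This is a function of $\zeta$, because $N$ divides $M$. We obtain

$$\begin{aligned}u&=\operatorname{Re}z_0^p+\psi+r^{d-p}\bigl(u_1+O(r^\rho)\bigr),\\ v&=\operatorname{Re}z_0^{2p}+r^d\bigl(v_1+r^{2N-1}\sin q\varphi+O(r^\rho)\bigr),\end{aligned}\tag{3}$$

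where

$$u_1=\operatorname{Re}\bigl(aBe^{i(M-2p)\varphi}+be^{i(M-2N+2p)\varphi}\bigr),$$

$$v_1=\operatorname{Re}\bigl(aAe^{i(M-p)\varphi}+ce^{i(M-2N+3p)\varphi}\bigr).$$

**Step 2: removing the symmetric part.** The formula for $F_0$ shows that $z_0(\bar w)=\overline{z_0(w)}$, and that $z_0(\omega w)=\omega z_0(w)$ whenever $\omega^p=1$. So $\operatorname{Re}z_0^p$ and $\operatorname{Re}z_0^{2p}$ are even, $2\pi$-periodic, real-analytic functions of $p\varphi$. They are therefore real-analytic functions of $(r,\cos p\varphi)$ on a neighbourhood of $\{0\}\times[-1,1]$. Thus

$$r^{-p}\operatorname{Re}z_0^p=\xi_r(\cos p\varphi),\qquad r^{-2p}\operatorname{Re}z_0^{2p}=\chi_r(\cos p\varphi),$$

with $\xi_r(x)=x+O(r^\rho)$ and $\chi_r(x)=2x^2-1+O(r^\rho)$. The function $G_r=\chi_r\circ\xi_r^{-1}$ is defined near $[-1,1]$ and satisfies $G_r'(x)=4x+O(r^\rho)$.

On the solid torus $|\zeta|=r^N$, replace $(u,v)$ by

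$$x=r^{-p}(u-\psi),\qquad y=r^{-d}\bigl(v-r^{2p}G_r(x)\bigr).$$

This change consists of fibrewise shears and positive rescalings, so it does not change the closed braid. By (3) and Taylor's formula for $G_r$, using $d-2p\ge\rho$, the curve becomes

$$x=\cos p\varphi+O(r^\rho),\qquad y=Y(\varphi)+r^{2N-1}\sin q\varphi+O(r^\rho), \tag{4}$$

where $Y=v_1-4u_1\cos p\varphi$.

**Step 3: the shadow.** Put $\alpha=N\varphi=\arg\zeta$ and $\beta=p\varphi$. On the $N$ sheets over a given $\alpha$, the angle $\beta$ takes the values $(p\alpha+2\pi j)/N$ modulo $2\pi$. Number the positions of the strands by decreasing $x$.

The graphs $x=\cos\beta$ cross exactly at the *levels* $\alpha=\pi\ell/p$, for $0\le\ell<2p$. At level $\ell$ there is one crossing for each $k\equiv\ell\pmod 2$ with $0<k<N$. It involves the sheets $\beta=\pm\pi k/N$, and the sheet $\beta=+\pi k/N$ moves from position $k$ to position $k+1$.

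All crossings are transverse double points. So for small $r$ the projection of (4) to the $(\alpha,x)$-cylinder has the same crossings, at parameters displaced by $O(r^\rho)$. The exponent of $\sigma_k$ is the sign of the difference of the $y$-values on the $+$ sheet and the $-$ sheet.

**Step 4: the signs.** At a level, $e^{iM\varphi}=e^{i(m+2p^2)\alpha}=e^{im\alpha}$. Hence, at a level,

$$Y=\operatorname{Re}\Bigl[ae^{im\alpha}\bigl(Ae^{-i\beta}-4Be^{-2i\beta}\cos\beta\bigr)+e^{i(m-2)\alpha}\bigl(ce^{3i\beta}-4be^{2i\beta}\cos\beta\bigr)\Bigr].$$

The difference between its values at $\beta$ and $-\beta$ is

$$2\sin\beta\;\operatorname{Re}\Bigl[iae^{im\alpha}(8B\cos^2\beta-A)+ie^{i(m-2)\alpha}\bigl((4c-8b)\cos^2\beta-c\bigr)\Bigr].$$

By (2), the bracket equals

$$(\cos^2\beta-\kappa)\bigl(-(i+s)e^{im\alpha}+se^{i(m-2)\alpha}\bigr)-i\eta\, e^{i(m-2)\alpha}.$$

For $\beta=\pi k/N$ the difference is therefore $2\sin(\pi k/N)\,S_k(\alpha)$. So the levels $1,\dots,p-1$ contribute $W$. Since $S_k(\alpha+\pi)=-S_k(\alpha)$ and $p$ is even, the levels $p+1,\dots,2p-1$ contribute $\overline W$.

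At the levels $0$ and $p$, every $S_k$ vanishes. There $\varphi\in(\pi/N)\mathbb Z$, and $q\equiv2\equiv2p\pmod{2N}$ gives $\sin q\varphi=\sin2\beta$. By (4), the difference of the $y$-values is

$$2r^{2N-1}\sin(2\pi k/N)+O(r^\rho).$$

As $\rho\ge2N$, each of these two levels contributes $Z$.

**Step 5: conclusion.** For every small $r>0$, the $N$ sheets over $|\zeta|=r^N$ are disjoint and form the closed braid $ZWZ\overline W$. In particular, $X$ is injective on a neighbourhood $D$ of $0$.

Since $u,v=O(r^p)$ and $p>N$, the function $r^{2N}+t(u^2+v^2)$ has positive $r$-derivative for small $r>0$, uniformly in $t\in[0,1]$. So for small $\varepsilon$ the hypersurfaces $|\zeta|^2+t(u^2+v^2)=\varepsilon^2$ cut $X(D)$ in a smooth family of embedded circles. Radial projection to $S^3$ turns this family into an isotopy from the closure of the braid to the knot of the branch point. ∎

## 4. Prescribing the braid $W$

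Write $N=2n+1$ and $\mu(k)=\min(k,N-k)$. The function $\mu$ maps the odd indices $0<k<N$ bijectively onto $\{1,\dots,n\}$, and likewise the even indices.

For $0\le\nu\le n$, let $\Omega(\nu)$ and $E(\nu)$ be obtained from $\Omega$ and $E$ by inverting those $\sigma_k$ with $\mu(k)\le\nu$. An *alternating word* is a product $\Lambda_1\cdots\Lambda_L$ in which $\Lambda_t=\Omega(\nu_t)^{\pm1}$ for odd $t$ and $\Lambda_t=E(\nu_t)^{\pm1}$ for even $t$.

**Lemma 2.** *Let $P\in\mathrm{Br}_N$ be a pure braid. Modulo $\Delta^2$, the braid $P\Delta$ equals an alternating word of length $L\equiv N\pmod{2N}$.*

*Proof.* Let $\Gamma$ be the group generated by all $\Omega(\nu)$ and $E(\nu)$. It contains each $\sigma_k^2$, which equals $\Omega(\nu-1)\Omega(\nu)^{-1}$ or $E(\nu-1)E(\nu)^{-1}$ with $\nu=\mu(k)$. So $\Gamma$ contains every braid obtained from the word $(\Omega E)^N$ by changing crossings.

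This word is a pure braid in which any two strands cross exactly twice. Pick two strands. Change crossings so that these two lie above all the others and cross each other positively, while the others lie at distinct constant heights. The braids obtained in this way are the standard generators of the pure braid group. Hence $P\in\Gamma$ and $P\Delta\in\Gamma$.

Write $P\Delta$ as a word in the generators of $\Gamma$ and their inverses. Modulo $\Delta^2$,

$$\Omega^{-1}=E\Omega\cdots E,\qquad \Omega=E^{-1}\Omega^{-1}\cdots E^{-1}\qquad(2N-1\text{ factors each}).$$

A letter $\Lambda$ of type $\Omega$ equals $\Omega^{-1}\Lambda\Omega$. It can therefore be replaced by a word of odd length whose types alternate, beginning and ending with type $E$. The same holds with the two types exchanged. Replacing every letter that stands in a position of the wrong parity gives an alternating word.

Finally, the permutations of $\Omega$ and $E$ are involutions whose product is an $N$-cycle. They generate a dihedral group of order $2N$. So the permutation of an alternating word determines its length modulo $2N$, and comparison with $\Delta$ gives $L\equiv N$. ∎

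For small $s$, the function $f$ has exactly $m$ zeros

$$0=\alpha_0<\alpha_1<\dots<\alpha_{m-1}$$

in $[0,\pi)$. They are simple, depend analytically on $s$, and equal $\pi j/m$ at $s=0$. Put $\gamma_j=-g(\alpha_j)/f'(\alpha_j)$. At $s=0$ we have $\gamma_j=\frac1m\sin(2\pi j/m)$. Hence for small $s$,

$$\gamma_j>0\qquad(0<j<m/2). \tag{5}$$

**Lemma 3.** *For all but countably many small $s$, the numbers $1,\alpha_1/\pi,\dots,\alpha_{m-1}/\pi$ are linearly independent over $\mathbb Q$.*

*Proof.* With $x=e^{2i\alpha}$,

$$2ie^{im\alpha}f(\alpha)=(x^m-1)-is(x-1)(x^{m-1}-1).$$

So the functions $x_j(s)=e^{2i\alpha_j(s)}$, for $1\le j\le m-1$, are the local branches of the inverse of

$$R(x)=i\,\frac{1+x+\dots+x^{m-1}}{1-x^{m-1}}.$$

This rational function has degree $m-1$. It satisfies $R(0)=i$, $R'(0)\ne0$ and $R(\infty)=-i$.

Suppose that $\sum e_j\alpha_j(s)$ is constant, where $e_j\in\mathbb Z$ and $e_l\ne0$ for some $l$. Then $\prod x_j^{e_j}$ is a non-zero constant, and this persists under analytic continuation.

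The complement of a finite set in the $x$-sphere is connected. We can therefore continue the branches to a punctured neighbourhood of $s=i$ so that $x_l$ becomes the branch tending to $0$. The other branches tend to points of $R^{-1}(i)$ different from $0$ and $\infty$. The product then tends to $0$ or $\infty$, a contradiction.

Thus every non-trivial integer combination of the $\alpha_j$ is a non-constant analytic function of $s$. It lies in $\pi\mathbb Z$ for only countably many $s$. ∎

**Proposition 4.** *For every pure braid $P\in\mathrm{Br}_N$ there are $m,s,p,\eta$ such that Proposition 1 applies and $W=P\Delta^{2e+1}$ for some $e\in\mathbb Z$.*

*Proof.* Take $\Lambda_1\cdots\Lambda_L$ from Lemma 2 and put $m=4L+1$. Fix a small $s$ for which (5) and the conclusion of Lemma 3 hold.

Put $h_k=1/\cos^2(\pi k/N)$. This is a strictly increasing function of $\mu(k)$. Fix $\eta_0>0$ so small that $|\eta_0\gamma_jh_k|<1/4$ for all $j$ and $k$, and take $\eta=\pi\eta_0/p$.

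Let $p\to\infty$. Since $\kappa\to0$, the function $S_k$ is a positive multiple of $f+\eta\,(h_k+o(1))\,g$. For large $p$ it has exactly $m$ zeros in $[0,\pi)$, all simple, and it is positive just to the right of its zero at $0$. By the implicit function theorem, its other zeros are $\pi\theta_{j,k}/p$, where

$$\theta_{j,k}=\frac{p\alpha_j}{\pi}+\eta_0\gamma_jh_k+o(1)\qquad(1\le j\le m-1). \tag{6}$$

If no $\theta_{j,k}$ is an integer, then Proposition 1 applies, and for $0<\ell<p$,

$$\operatorname{sign}S_k(\pi\ell/p)=(-1)^{\#\{j\,:\,\theta_{j,k}<\ell\}}. \tag{7}$$

Call $(\theta_{j,k})_k$ the $j$-th *front*. For large $p$, distinct fronts are far from each other and from $0$ and $p$. We use two kinds of position for a front.

- It is *idle after $t$* if there is an integer $\ell\equiv t\pmod{2N}$ with $\theta_{j,k}\in(\ell,\ell+1)$ for all $k$.
- It has *type $(t,\nu)$* if there is an integer $\ell\equiv t\pmod{2N}$ with $\theta_{j,k}\in(\ell-1,\ell)$ for $\mu(k)\le\nu$ and $\theta_{j,k}\in(\ell,\ell+1)$ for $\mu(k)>\nu$.

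In the second case, (7) determines the contribution of level $\ell$ to $W$. For odd $j$ it is $\Omega(\nu)$ or $E(\nu)$, according as $t$ is odd or even. For even $j$ it is the inverse of this braid.

By (6), any prescribed idle position holds for large $p$ once $p\alpha_j/\pi \bmod 2N$ lies in a suitable open interval independent of $p$. By (5) and the monotonicity of $h_k$, the same is true of any prescribed type when $j<m/2$.

Write $p=N+1+2Np'$. By Lemma 3 and Kronecker's theorem, the vector $(p'\alpha_j/\pi)_j$ visits every non-empty open subset of $(\mathbb R/\mathbb Z)^{m-1}$ for arbitrarily large $p'$. We can therefore prescribe all fronts simultaneously, as follows.

- If $\Lambda_t$ has exponent $+1$, front $2t-1$ has type $(t,\nu_t)$ and front $2t$ is idle after $t$.
- If $\Lambda_t$ has exponent $-1$, front $2t-1$ is idle after $t-1$ and front $2t$ has type $(t,\nu_t)$.
- Every front $j>2L$ is idle after $L$.

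Then $L$ of the levels contribute $\Lambda_1,\dots,\Lambda_L$, in this order. The fronts divide the remaining levels into runs on which all exponents agree. By the prescriptions above, the length of each run is divisible by $2N$. For the last run this uses $p-1\equiv N\equiv L\pmod{2N}$. So each run contributes a power of the central element $\Delta^2$, and $W=P\Delta$ modulo $\Delta^2$. ∎

## 5. A normal form for knots

Put

$$C_n^+=\Omega_n^{-1}E_n,\qquad C_n^-=\overline{C_n^+}=\Omega_nE_n^{-1}.$$

**Proposition 5.** *For every oriented knot $K$ there are $n\ge2$ and a pure braid $P\in\mathrm{Br}_n$ such that the closure of $C_n^+P$ is $K$ and the closure of $C_n^-P$ is the unknot.*

*Proof.* A *crossing ball* of an oriented knot is a ball together with an orientation-preserving identification with a two-strand braid box, in which the knot appears as $\sigma_1^{\pm1}$. The exponent is the *sign* of the ball. *Switching* the ball reverses this exponent.

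**Step 1.** *For some $n\ge2$, the knot $K$ has disjoint crossing balls $x_1,\dots,x_{n-1}$ such that:*

1. *$x_k$ has sign $(-1)^k$;*
2. *$K$ visits them in the cyclic order $x_1,\dots,x_{n-1},x_{n-1},\dots,x_1$;*
3. *switching all of them gives the unknot.*

For the unknot, take one negative curl. Every knot arises from the unknot by crossing changes. So we may assume that $K$ is obtained by switching a crossing ball $y$ of a knot $J$ that already has such a system.

Call the arc of $J$ between the two consecutive visits to $x_{n-1}$ the *end arc*. Adding a curl of sign $(-1)^n$ to the end arc lengthens the system by one. After doing this if necessary, we may assume that $y$ has sign $(-1)^n$ once it is switched.

Move $y$, by an ambient isotopy preserving $J$, until both of its strands lie in the end arc. The balls $x_k$ are left where they were. Every crossing ball can be shrunk to a thin neighbourhood of an arc joining its two strands. By general position we can make these arcs disjoint, and hence also the balls. Now switch $y$ and call it $x_n$. This gives the required system for $K$.

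**Step 2.** *There are $e\ge0$ and $Q\in\mathrm{Br}_{n+e}$ with the following property.*

> $(\ast)_{n,e}$ The closures of $C_n^+Q$ and $C_n^-Q$ are $K$ and the unknot, respectively. Each cycle of the permutation of $Q$ contains exactly one of $1,\dots,n$.

Here $C_n^\pm$ acts on the first $n$ strands.

Rotation of a two-strand box through $\pi$ about its axis preserves both $\sigma_1$ and $\sigma_1^{-1}$. So we may assume that the two right-hand endpoints of $x_k$ are joined to the two left-hand endpoints of $x_{k+1}$, for every $k$. The two joining arcs run in opposite directions. Choose the one that runs from the odd-numbered ball to the even-numbered ball.

The balls $x_k$, together with thin tubes around the chosen arcs, form one ball. In it, $K$ appears as the braid box $C_n^+$, with $x_k$ corresponding to $\sigma_k$. Switching all the $x_k$ turns the box into $C_n^-$. The arcs of $K$ outside the box join its $j$-th output to its $j$-th input, for each $j$.

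Make the box small and place it so that its strands run positively around an axis. Alexander's braiding procedure moves only arcs that run the wrong way, so it can be carried out in the complement of the box. The result is a braid $Q$ satisfying $(\ast)_{n,e}$.

**Step 3.** *If $(\ast)_{n,e}$ can be satisfied with $e>0$, then so can $(\ast)_{n+2,e-1}$.*

Let $j\le n$ lie in the same cycle of $Q$ as $n+1$. In $C_{n+2}^\pm$, only the letters $\sigma_j$ and $\sigma_{j+1}$ involve position $j+1$. One strand $\tau$ passes through both of these crossings and through no others. Their exponents are opposite, so $\tau$ passes once over and once under.

Join output $j+1$ to input $j+1$ by an arc lying above everything else. This arc and the piece of strand crossing over $\tau$ form a single overpass. Its two ends lie on the same side of $\tau$, next to the two crossings, so it can be replaced by a short arc without crossings. We are left with a braid $T^\pm\in\mathrm{Br}_{n+1}$, in which the two crossings have become one. For both signs, $\tau$ is on top at this crossing.

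Explicitly, for odd $j$ the subword $\sigma_j^{\mp1}\sigma_{j+1}^{\pm1}$ becomes $\sigma_j$. For even $j$ the subword $\sigma_{j+1}^{\mp1}\sigma_j^{\pm1}$ becomes $\sigma_j^{-1}$. All indices above $j+1$ drop by one.

Deleting $\tau$ from $T^\pm$ leaves $C_n^\pm$, since the indices above $j+1$ have then dropped by two. As $\tau$ lies on top, we can pull it across to position $n+1$. This gives

$$T^\pm=H\,C_n^\pm H',$$

with $H,H'\in\mathrm{Br}_{n+1}$ independent of the sign. Put $Q'=H'^{-1}QH^{-1}$. Then $T^\pm Q'$ is conjugate to $C_n^\pm Q$.

In $T^\pm$, the input of $\tau$ has the same position as the $j$-th output of $C_n^\pm$. The output of $\tau$ has the same position as the $j$-th input of $C_n^\pm$. Every other input of $C_n^\pm$ has the same position as the corresponding output. Passing from $Q$ to $Q'$ therefore splits the cycle through $j$ and $n+1$ into two, and each cycle of $Q'$ contains exactly one of $1,\dots,n+1$.

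Insert into $Q'$ a straight strand between positions $j$ and $j+1$, lying above all the others. Call the result $Q''\in\mathrm{Br}_{(n+2)+(e-1)}$. By the definition of $T^\pm$, the braids $C_{n+2}^\pm Q''$ and $T^\pm Q'$ have the same closure. Each cycle of $Q''$ contains exactly one of $1,\dots,n+2$. This proves Step 3.

Repeating Step 3, we reach $e=0$. The condition on cycles then says that $Q$ is pure, and we take $P=Q$. ∎

## 6. Proof of the theorem

Take $n$ and $P$ from Proposition 5. Put $N=2n+1$, and regard $P$ as a pure braid on the first $n$ of $N$ strands. Choose the remaining parameters by Proposition 4 and (2).

Write $*$ for the automorphism $\sigma_k\mapsto\sigma_{N-k}$, which is conjugation by $\Delta$. By Proposition 1, $X$ is injective near $0$, and its knot is the closure of

$$ZWZ\overline W=Z\,P\Delta^{2e+1}\,Z\,\overline P\Delta^{-2e-1}=Z\,P\,Z^*\,\overline P^{\,*}. \tag{8}$$

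Here

$$Z^*=\prod_{k\text{ odd},\ k\le n}\sigma_k^{-1}\prod_{k\text{ odd},\ k>n}\sigma_k .$$

The braid $P$ involves only $\sigma_1,\dots,\sigma_{n-1}$, and $\overline P^{\,*}$ involves only $\sigma_{n+2},\dots,\sigma_{2n}$. So each of $\sigma_n$ and $\sigma_{n+1}$ occurs exactly once in the last word of (8). Its closure is therefore the connected sum of the closures of two subwords, one on the first $n$ strands and one on the last $n$ strands.

The first subword is $E_nP\,\Omega_n^{-1}$. It is conjugate to $C_n^+P$, so its closure is $K$.

After applying $*$, the second subword is $\Omega_n^{-1}E_n\overline P=\overline{C_n^-P}$. Its closure is the mirror image of the unknot, hence the unknot.

The knot of the branch point is therefore $K$. ∎
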